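\documentclass[a4paper,leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thmIntr}{Theorem}
\renewcommand{\thethmIntr}{\Alph{thmIntr}}
\newtheorem{corIntr}[thmIntr]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{setup}[thm]{Set-up}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}

\title[Plane curves with general singular points]{On the moduli of plane curves with singular points in general position}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
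We prove that the general curve of genus $g$ has a plane model with ordinary singular points in general position only if $g\le 10$. This settles a problem going back to Beniamino Segre (1930), without assuming the Segre--Harbourne--Gimigliano--Hirschowitz conjecture. More precisely, we compute in every genus the largest number of moduli of a family of smooth curves on blow-ups of the plane at general points. For $g\ge 21$ we show that only pentagonal curves reach this number.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the curves that one can write down by choosing general points in the complex projective plane and prescribing a multiplicity at each of them. Let
\[
\cL=\cL(d;m_1,\dots,m_k)
\]
be the linear system of curves of degree $d$ with multiplicity at least $m_i$ at general points $p_1,\dots,p_k$. We call $\cL$ \emph{irreducible of genus $g$} if it is non-empty and its general member is integral of geometric genus $g\ge2$. We call it \emph{resolved} if moreover this member becomes smooth on the blow-up of the $p_i$. Letting both the points and the curve vary, we obtain an irreducible closed subvariety
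\[
M(\cL):=\overline{\{[C]\ |\ C \text{ is the normalization of a general member of }\cL\}}\subset\cM_g ,
\]
and we put $\mu(\cL):=\dim M(\cL)$.

If the singularities of a family of integral plane curves are ordinary multiple points in general position, then its general member belongs to a resolved system of the same genus. Severi proved that $\cM_g$ is unirational for $g\le 10$ by finding a dominant family of this kind. Our first result says that no choice of degree and multiplicities takes his construction further.

\begin{thmIntr}\label{thmA}
There is an irreducible system $\cL$ with $M(\cL)=\cM_g$ if and only if $g\le10$. In particular, for $g\ge 11$ no family of plane curves with ordinary singular points in general position dominates $\cM_g$.
\end{thmIntr}

Nothing is assumed about the dimension of $\cL$. The system may consist of a single curve, and this curve may have negative self-intersection on the blow-up. Such unexpected systems are the main difficulty. We do not show that they do not exist. We show instead that their members carry many special line bundles.

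\begin{thmIntr}\label{thmB}
Let $\cL$ be an irreducible system of genus $g$ and dimension $r$, whose general member has multiplicity exactly $m_i\ge 2$ at $p_i$ for all $i$. Let $C$ be the normalization of this member, and put
\[
s:=r-\Big(3d+g-1-\sum m_i\Big).
\]
Then for every $I\subset\{1,\dots,k\}$ there is a line bundle $L_I$ on $C$ with
\[
h^0(L_I)\ge r+2|I|,\qquad h^1(L_I)\ge s-\sum_{i\in I}(m_i-2).
\]
\end{thmIntr}

This is enough to determine how far $M(\cL)$ must be from $\cM_g$.

\begin{thmIntr}\label{thmC}
Let $\cL$ be an irreducible system of genus $g\ge 11$. Then $\mu(\cL)\le 2g+7$. If $\cL$ is resolved, then
\[
\mu(\cL)\le
\begin{cases}
2g+7&\text{if } g=11,12,\\
2g+6&\text{if } 13\le g\le 17,\\
2g+5&\text{if } g\ge 18,
\end{cases}
\]
and this bound is attained for every $g$. Moreover, if $g\ge 21$, a resolved system attains it if and only if $M(\cL)$ is the locus of curves of gonality at most $5$.
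\end{thmIntr}

Since $3g-3>2g+7$ for $g\ge11$, Theorem \ref{thmA} follows from Theorem \ref{thmC} and from Severi's construction, for which we refer to \cite{AS} and \cite[\S2.1]{Verra}. The locus of curves of gonality at most $n$ has dimension $\min\{3g-3,\,2g+2n-5\}$, so we also get:

\begin{corIntr}\label{corD}
Suppose that $n\ge7$ and $g\ge 11$, or that $n=6$ and $g\ge13$. Then no family of plane curves with ordinary singular points in general position dominates the locus of curves of gonality at most $n$ in $\cM_g$.
\end{corIntr}

The table lists extremal families. A bidegree refers to a model on $\PP^1\times\PP^1$ with general singular points; projection from a node turns it into a resolved system.

\begin{center}
\begin{tabular}{|c||c|l|}
\hline
genus $g$ & maximum of $\mu$ (resolved systems) & attained by\\
\hline
$g\le 10$ & $3g-3$ & nodal plane curves (Severi)\\
$11$ & $29$ & nodal plane curves of degree $9$\\
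$12,\ 13$ & $31,\ 32$ & curves of bidegree $(6,7)$\\
$14,\ 15$ & $34,\ 36$ & curves of bidegree $(6,8)$\\
$16,\ 17$ & $38,\ 40$ & curves of bidegree $(6,9)$\\
$g\ge18$ & $2g+5$ & curves of bidegree $(5,\lceil g/2\rceil+1)$\\
\hline
\end{tabular}
\end{center}

\subsection{Motivations}
For nodal curves, a count of conditions and the Brill--Noether theorem show that Severi's method stops at genus $10$. Segre \cite{Segre} tried to pass this limit by allowing points of higher multiplicity. He was led to ask whether the singular points of a plane curve with general moduli can be in general position; see the Introduction and \S2.2 of Verra's survey \cite{Verra}. The evidence collected there is negative, but it rests on the non-speciality of linear systems with general base points. That property is predicted by the Segre--Harbourne--Gimigliano--Hirschowitz (SHGH) conjecture, which is open. A proof of the weaker conjecture of Nagata was announced this year (see \cite{Tevelev}); we make no use of it.

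The variety $M(\cL)$ is unirational. Hence Theorem \ref{thmA} was known for $g\ge22$, where $\cM_g$ is of general type by \cite{HM,EH,FJP}. No such argument is possible for $11\le g\le 14$, where $\cM_g$ is unirational (see \cite{Verra}). To our knowledge there was no unconditional answer for $11\le g\le 21$.

Theorem \ref{thmC} has two close predecessors. Castorena and Ciliberto \cite{CaCi} keep the surface fixed, and prove that a single linear system of genus $g\ge22$ has at most $2g+1$ moduli. In our situation the surface moves, and it may account for all the moduli. Arbarello and Cornalba \cite{AC81}, following Segre, use plane models with general singular points to prove that the Hurwitz spaces of degree at most $5$, and a few others, are unirational. Corollary \ref{corD} shows that higher multiplicities cannot add any case with $g\ge13$.

\medskip
\textbf{Proofs.} In Section \ref{sec2} we contract the rational $2$-form of the plane against the vectors that move the points $p_i$, $i\in I$, and fix the others. This produces the sections in Theorem \ref{thmB}. The contraction is a form of the classical characteristic map; we use it on the normalization, with no hypothesis on the singularities, as Lam, Moretti and Passeri do in \cite{LMP}. The idea of moving a single multiple point is due to Ein--Lazarsfeld \cite{EL} and Xu \cite{Xu}, and its relation with the gonality to Bastianelli \cite{Bas} and Knutsen--Syzdek--Szemberg \cite{KSS}. Here we move many points at once and keep track of $h^1$.

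In Section \ref{sec3} we prove the upper bounds. A system with many moduli has many base points. Its iterated adjoints have non-negative square, so either many of the points have low multiplicity or $s$ is large. If $s>0$, in both cases some $L_I$ is too special for a curve with so many moduli. If $s=0$, the adjoints alone give the result. In Section \ref{sec4} we construct the extremal families.

\section{Special line bundles on curves with general multiple points}\label{sec2}

\subsection{Preliminaries}
Put $m_i=0$ for $i>k$. We call an irreducible system \emph{standard} if its general member has multiplicity exactly $m_i$ at $p_i$, and
\[
m_1\ge\dots\ge m_k\ge 2,\qquad d\ge m_1+m_2+m_3 .
\]

\begin{lem}\label{standard}
For every irreducible system $\cL$ there is a standard system $\cL'$ with $M(\cL')=M(\cL)$, which is resolved if $\cL$ is.
\end{lem}

\begin{proof}
Replacing the $m_i$ by the true multiplicities does not change the system. A point with $m_i=0$ can be forgotten. So can a point with $m_i=1$: as $p_i$ moves, $\cL$ is a moving hyperplane in the system with $p_i$ forgotten, so the two systems have the same general members. Now order the points. If $k\le2$, then $d\ge m_1+m_2$ by B\'ezout's theorem. If $k\ge 3$ and $d<m_1+m_2+m_3$, apply the quadratic transformation centred at $p_1,p_2,p_3$. It takes general points to general points, changes neither the blow-up nor the strict transform, and lowers $d$. We conclude by induction on $d$.
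\end{proof}

\begin{setup}\label{setup}
Let $\cL$ be as in Theorem \ref{thmB}. The pairs formed by $(p_1,\dots,p_k)$ and a member of $\cL$ make up a $\PP^r$-bundle over an open subset of $(\PP^2)^k$. Let $B$ be a dense open subset of this bundle over which the curves are integral and have a simultaneous normalization $\mathcal C\to B$. Let $\pi:\mathcal C\to\PP^2$ be the natural map. We have $\dim B=2k+r$. Since $g\ge2$, the $\mathrm{PGL}_3$-orbit of each of our curves has dimension $8$, so
\begin{equation}\label{count}
\mu(\cL)\le 2k+r-8 .
\end{equation}

Fix a very general $y\in B$. The map $B\to|\cO_{\PP^2}(d)|$ has finite fibres, because the $p_i$ are singular points of the curve. It is therefore an immersion at $y$.

Let $S$ be the blow-up of the corresponding points, with line class $H$, exceptional curves $E_i$ and canonical class $K$. Let $\Gamma\sim dH-\sum m_iE_i$ be the strict transform of the curve, $C$ its normalization, and $D_i$ the pull-back of $E_i$ to $C$. Put
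\[
\kappa:=K\cdot\Gamma=\sum m_i-3d,\qquad \delta:=p_a(\Gamma)-g .
\]
Thus $\cL$ is resolved if and only if $\delta=0$. By adjunction and by the definition of $s$,
\begin{equation}\label{basic}
\Gamma^2=2g-2+2\delta-\kappa,\qquad \kappa=g-1+s-r .
\end{equation}
Riemann--Roch gives $r=\frac12(\Gamma^2-\kappa)+h^1(\cO_S(\Gamma))$. Hence
\begin{equation}\label{sdelta}
s=\delta+h^1(\cO_S(\Gamma)),\qquad\text{and in particular}\qquad 0\le\delta\le s .
\end{equation}
Finally, $k_j$ denotes the number of indices $i$ with $m_i=j$.
\end{setup}

For $I\subset\{1,\dots,k\}$ define
\[
L_I:=\omega_C\Big(3H-\sum_{i\notin I}D_i\Big),\qquad a_I:=r+2|I|,\qquad b_I:=s-\sum_{i\in I}(m_i-2).
\]
Let $T_I\subset T_yB$ be the space of vectors that fix, to first order, all the $p_i$ with $i\notin I$. It has dimension $a_I$. The following statement contains Theorem \ref{thmB}.

\begin{thm}\label{contraction}
We have $\deg L_I=g-1+a_I-b_I$, and there is an injection $T_I\to H^0(L_I)$. Consequently $h^0(L_I)\ge a_I$ and $h^1(L_I)\ge b_I$.
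\end{thm}

\begin{proof}
The degree is $2g-2-\kappa+\sum_{i\in I}m_i$, which has the stated value by \eqref{basic}. The bound on $h^1$ then follows from the bound on $h^0$ by Riemann--Roch.

Take $\xi\in T_yB$ and lift it locally to $\mathcal C$. Contract the pull-back of a local $2$-form on $\PP^2$ with the lift, and restrict to $C$. The result does not depend on the lift, so we obtain a linear map
\[
c:T_yB\longrightarrow H^0\big(\omega_C\otimes\pi^*\omega_{\PP^2}^{-1}\big)=H^0(\omega_C(3H)).
\]
In terms of a fibre coordinate $z$ we have $c(\xi)=(\partial_\xi\pi\wedge\partial_z\pi)\,dz$.

Suppose that $c(\xi)=0$. Then $\partial_\xi\pi$ is tangent to the plane curve at its general point. Let $F$ be the equation of the curve, viewed as a function of the point of $B$. Differentiating $F\circ\pi=0$, we see that $\partial_\xi F$ vanishes on the curve, so it is a scalar multiple of $F$. Since $B\to|\cO_{\PP^2}(d)|$ is an immersion at $y$, we get $\xi=0$. Thus $c$ is injective.

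Let $q\in C$ appear in $D_i$ with multiplicity $e\ge 1$. As $y$ is general, the points of $D_i$ move near $y$ in disjoint sections, with constant multiplicities. So we can choose $z$ near $q$ such that, in affine coordinates,
\[
\pi=p_i+z^e w ,
\]
where $w$ is holomorphic on $\mathcal C$ and $p_i$ depends only on the point of $B$. If $\partial_\xi p_i=0$, then $\partial_\xi\pi$ is divisible by $z^e$, and so is $c(\xi)$. Hence $c(T_I)\subset H^0(L_I)$.
\end{proof}

\subsection{Examples and discussion}
\mbox{}

\textbf{One moving point.} If $\cL$ is resolved, then $L_I=\cO_\Gamma(\Gamma+\sum_{i\in I}E_i)$. For $I=\{i\}$ we recover the known fact that $\Gamma^2+m_i$ is at least the gonality of $C$; compare \cite{Xu,Bas,KSS}.

\textbf{Sharpness.} If $s=0$ and all $m_i=2$, then $\cO_\Gamma(\Gamma)$ is non-special, and so is every $L_I$. Both inequalities of Theorem \ref{contraction} are then equalities.

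\textbf{Low multiplicities.} We will need one case of the SHGH conjecture. Ciliberto and Miranda prove in \cite[\S8]{CM} that a non-empty system $\cL(d;m_1,3,\dots,3)$ has the expected dimension, unless some $(-1)$-curve meets its class in degree at most $-2$. Terracini's classical argument allows us to add double points.

\begin{lem}\label{triple}
If $\cL$ is standard and $m_2=3$, then $h^1(\cO_S(\Gamma))=0$.
\end{lem}

\begin{proof}
Let $I$ be the set of double points, and let $\cL'$ be obtained by forgetting them. The class of $\cL'$ contains an integral curve of positive genus, so it meets every $(-1)$-curve non-negatively. Hence $\cL'$ has the expected dimension.

For $\xi\in T_I$, the form $\partial_\xi F$ satisfies the conditions defining $\cL'$. It also vanishes at $p_i$ for $i\in I$, as we see by differentiating $F(p_i)=0$ and using that $F$ is singular at $p_i$. These $k_2$ general points impose independent conditions on $\cL'$, since $F$ passes through them. Therefore $r+2k_2\le\dim\cL'-k_2$. This says that $\cL$ has the expected dimension.
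\end{proof}

\subsection{Bounds from the adjoint systems}
Call a class $D=eH-\sum c_iE_i$ \emph{standard} if $c_1\ge\dots\ge c_k\ge0$ and $e\ge c_1+c_2+c_3$, where $c_i=0$ for $i>k$. As in \cite{Harb}, we can then write
\begin{equation}\label{decomp}
D=\sum_{j=0}^k\alpha_jG_j,\qquad \alpha_0=e-c_1-c_2-c_3\ge0,\qquad \alpha_j=c_j-c_{j+1}\ge0\quad(j\ge1),
\end{equation}
where $G_0=H$, $G_1=H-E_1$, $G_2=2H-E_1-E_2$ and $G_j=3H-E_1-\dots-E_j$ for $j\ge3$. The classes $G_0,G_1,G_2$ are nef. With the notation $x_+=\max\{x,0\}$, put
\[
A_x:=(d-3x)H-\sum(m_i-x)_+E_i .
\]
If $\cL$ is standard and $1\le x\le m_3$, then $A_x$ is standard.

\begin{lem}\label{adjoint}
Let $\cL$ be standard, with $k\ge3$.
\begin{enumerate}
\item For $1\le x\le m_3$ we have $A_x^2\ge0$. Equivalently,
\begin{equation}\label{Qx}
x^2(k-9)\le 2g-2+2\delta+(2x-1)\kappa+\sum(x-m_i)_+^2 .
\end{equation}
\item If $m_3\ge3$, then either $d-m_1=6$ and $m_2=3$, or
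\begin{equation}\label{P}
6(k-9)\le g+\delta+3\kappa+k_2 .
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
(1) We first show that $A_1=K+\Gamma$ is nef. Suppose that $A_1\cdot Z<0$ for an integral curve $Z$. Then $Z\ne\Gamma$ and $Z\neq E_i$, since $A_1\cdot\Gamma=2p_a(\Gamma)-2>0$ and $A_1\cdot E_i>0$. Hence $K\cdot Z<0$, and $G_j\cdot Z\ge-K\cdot Z>0$ for $j\ge3$. This contradicts \eqref{decomp} for $D=A_1$. So $A_1$ is nef, and $A_1^2\ge0$.

The function
\[
\varphi(x)=d-3x-\Big(\sum(m_i-x)_+^2\Big)^{1/2}
\]
is concave. We have just seen that $\varphi(1)\ge0$, and $\varphi(m_3)\ge d-m_1-m_2-m_3\ge0$. Thus $\varphi\ge0$ on $[1,m_3]$, and $A_x^2\ge0$ there. To get \eqref{Qx}, expand
\[
A_x^2=(\Gamma+xK)^2+\sum(x-m_i)_+^2
\]
using \eqref{basic} and $K^2=9-k$.

(2) Write $D=A_3=eH-\sum c_iE_i$. We have $D\cdot(D+K)=(\Gamma+3K)\cdot(\Gamma+4K)+2k_2$. So \eqref{P} is equivalent to $D\cdot(D+K)\ge-2$. This holds by (1) if $K\cdot D\ge0$, so assume $K\cdot D<0$.

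We have $D\cdot G_j\ge0$ for $j\le2$ and $D\cdot G_j\ge-K\cdot D$ for $j\ge3$. By \eqref{decomp} it follows that $D^2\ge-c_3\,K\cdot D$, and we are done if $c_3\ge1$. If $c_3=0$, then
\[
D\cdot(D+K)+2=(e-1)(e-2)-c_1(c_1-1)-c_2(c_2-1).
\]
For $c_2\ge1$ this is at least $2(c_1-1)(c_2-1)\ge0$, because $e\ge c_1+c_2$. For $c_2=0$ it is non-negative if $e>c_1$. The remaining case $c_2=0$, $e=c_1$ is the stated exception.
\end{proof}

\section{An application to the number of moduli}\label{sec3}

In this section we prove the upper bounds of Theorem \ref{thmC}. We use three classical dimension counts.
\begin{itemize}
\item Curves of gonality at most $n$ form an irreducible locus of dimension $\min\{3g-3,\,2g+2n-5\}$ in $\cM_g$ (see \cite{AC81}).
\item Curves with a map of degree at least $2$ onto a curve of positive genus lie in countably many loci of dimension at most $2g-2$, by the Hurwitz formula.
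\item Integral plane curves of degree $e$ and geometric genus $g$ depend on at most $3e+g-1$ parameters (see \cite{AC83}).
\end{itemize}

We say that a pair of integers $(a,b)$ \emph{occurs} on $C$ if some line bundle on $C$ has $h^0\ge a$ and $h^1\ge b$. By Serre duality, $(b,a)$ then occurs as well.

\begin{lem}\label{special}
Let $M\subset\cM_g$ be irreducible of dimension $2g+\eps$, with $\eps\ge0$. Let $C$ be a very general curve of $M$, of gonality $n$, and suppose that $(a,b)$ occurs on $C$.
\begin{enumerate}
\item If $b\ge1$, then $a\le g$. If $a,b\ge1$, then $a+b\le g+1$.
\item If $a\ge2$, then $b\le g+1-n$.
\item If $a\ge2$ and $b\ge1$, then $b+(n-1)(a-1)\le g$ or $a+3b\le 2g-\eps$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $a=h^0(L)$ and $b=h^1(L)$, so that $\deg L=g-1+a-b$. Part (1) follows from Clifford's theorem. For (2), subtract $a-2$ points from $L$ to get a pencil of degree $g+1-b$.

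For (3), let $C'\subset\PP^{a-1}$ be the image of $C$ under $|L|$. If $C'$ is rational, then $\deg L\ge n(a-1)$, which is the first inequality. Otherwise $a\ge3$, and $C\to C'$ is birational because $\dim M>2g-2$.

In the latter case, project $C'$ from $a-3$ of its general points. We get a birational plane model of $C$ of some degree $e\le g+2-b$. Since $a\le g$, the hyperplane bundles of these models depend on $a-3$ parameters. Taking projectivities into account, $C$ has a family of plane models of degree $e$ of dimension at least $a+5$. The curves with this property form a constructible subset of $\cM_g$ of dimension at most $3e+g-1-(a+5)$. As $C$ is very general in $M$,
\[
2g+\eps\le 3(g+2-b)+g-1-(a+5)=4g-a-3b.\qedhere
\]
\end{proof}

\begin{prop}\label{main}
Let $\cL$ be a standard system of genus $g\ge11$, with $\mu(\cL)=2g+\eps$. Assume that the curve $C$ of Set-up \ref{setup} has gonality $n\ge6$. Then neither of the following holds:
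\begin{enumerate}
\item[(I)] $\eps\ge8$;
\item[(II)] $\delta=0$, and either $\eps=7$ and $g\ge13$, or $\eps=6$ and $g\ge18$, or $\eps=5$ and $g\ge21$.
\end{enumerate}
\end{prop}

\begin{proof}
Assume (I) or (II). Projection from $p_1$ (or from any point, if $k=0$) shows that $d-m_1\ge n\ge6$. Also $\eps\le 2n-5$, so $n\ge7$ in case (I).

\medskip
\textbf{Step 1: we have $k\ge3$.} Suppose that $k\le2$, and write $\Gamma$ as in \eqref{decomp}. Then $-\kappa=3\alpha_0+2\alpha_1+4\alpha_2>0$. So $\deg L_\emptyset>2g-2$, and Theorem \ref{contraction} with \eqref{sdelta} gives $s=\delta=0$. Moreover
\[
\Gamma^2=\alpha_0d+\alpha_1(d-m_1)+\alpha_2(2d-m_1-m_2)\ge\alpha_0^2+6\alpha_1+12\alpha_2\ge-3\kappa-20,
\]
because $(\alpha_0-4)(\alpha_0-5)\ge0$. By \eqref{basic} we get $-\kappa\le g+9$ and $r\le 2g+8$. Now \eqref{count} gives $\eps\le4$, a contradiction.

\medskip
\textbf{Step 2: we have $s\ge1$.} Suppose that $s=0$, so that $\delta=0$. Let $A=A_2=\Gamma+2K$ and $t=-K\cdot A=2k-18-\kappa$. From \eqref{count} and \eqref{basic} we obtain
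\begin{equation}\label{regular}
t\ge g+\eps-9,\qquad A^2+2t=A\cdot\Gamma=2g-2+\kappa\le 3g-3 .
\end{equation}
Let $l$ be the number of indices with $m_i\ge3$. A direct expansion gives $A^2-2t=A_3^2+l-9$. We claim that $A_3^2+l\ge1$, unless $l=0$ and $d=9$.
\begin{itemize}
\item If $l\ge3$, use Lemma \ref{adjoint}(1).
\item If $l=0$, then $A_3^2=(d-9)^2$.
\item If $l=1$, or if $l=2$ and $m_2=3$, then $A_3^2=(d-9)^2-(m_1-3)^2\ge0$, since $d-m_1\ge6$.
\item If $l=2$ and $m_2\ge4$, then $d\ge m_1+m_2+2$ gives $A_3^2\ge2(m_1-4)(m_2-4)-1\ge-1$.
\end{itemize}
In the exceptional case $t=9$, so $g\le18-\eps$. This is incompatible with (I) and (II).

In all other cases $A^2\ge2t-8$, and \eqref{regular} yields $g\le41-4\eps$. Equality forces $t=32-3\eps$ and $A^2=2t-8$. As $A^2\equiv t \pmod 2$, it requires $\eps$ to be even. Hence $g\le 20,\,17,\,12$ for $\eps=5,\,6,\,7$ respectively, and $g\le9$ for $\eps\ge8$. This is again a contradiction.

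\medskip
\textbf{Step 3: the inequalities for $s\ge1$.} Let $(a_j,b_j)$ be the pair $(a_I,b_I)$ for $I=\{i\ |\ m_i\le j\}$. Explicitly,
\[
(a_2,b_2)=(r+2k_2,\,s),\quad (a_3,b_3)=(a_2+2k_3,\,s-k_3),\quad (a_4,b_4)=(a_3+2k_4,\,b_3-2k_4).
\]
These pairs occur on $C$ by Theorem \ref{contraction}. If $b_j\ge1$, then $a_j\le g$ by Lemma \ref{special}(1). On the other hand $r+2k\ge2g+13$ by \eqref{count}. So at least three points then have multiplicity greater than $j$:
\begin{equation}\label{m3}
b_j\ge1\quad\Longrightarrow\quad m_3\ge j+1 .
\end{equation}
In particular $m_3\ge3$.

The exception in Lemma \ref{adjoint}(2) does not arise. Indeed it would give $n=6$, so we would be in case (II) and $\delta=0$. Lemma \ref{triple} and \eqref{sdelta} would then give $s=0$.

Now substitute $2(k-9)\ge2g+\eps-10-r$ and $\kappa=g-1+s-r$ into \eqref{P}, and into \eqref{Qx} for $x=4$ and $x=5$. In view of \eqref{m3} we get
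\begin{align}
2g+3\eps-27&\le 3s+\delta+k_2, \label{N3}\\
7g+8\eps-71&\le 7s+2\delta+r+4k_2+k_3 &&\text{if } b_3\ge1,\label{N4}\\
28g+25\eps-228&\le 18s+4\delta+7r+18k_2+8k_3+2k_4 &&\text{if } b_4\ge1.\label{N5}
\end{align}
The next three steps cover all possibilities.

\medskip
\textbf{Step 4: the case $b_3\le2$.} If $s=1$, then $2k_2\le g$, and \eqref{N3} gives $2g-12\le4+g/2$. This is false for $g\ge11$.

So $s\ge2$ and $k_3\ge s-2$. Let $I$ consist of all the double points and of $s-2$ triple points. We find that $(2,\,r+2k_2+2s-4)$ occurs. By Lemma \ref{special}(2),
\[
2(s+k_2)\le g+5-n .
\]
In case (I), \eqref{N3} now gives $2g-3\le4(s+k_2)\le2g-4$, which is absurd.

In case (II) it gives $2g+3\eps-27\le 3s+k_2\le \frac32(g-1)$, that is, $g\le51-6\eps$. The only possibility is $\eps=5$, $g=21$ and $s=10$. Taking for $I$ a set of seven triple points, we then see that $(3,14)$ occurs. This violates both inequalities of Lemma \ref{special}(3).

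\medskip
\textbf{Step 5: the case $b_3\ge3$ and $b_4\le0$.} Write $(a,b)=(a_3,b_3)$ and $\sigma=a+b$. Since $\delta\le s=b+k_3$, inequality \eqref{N4} implies
\begin{equation}\label{N4bis}
7g-7\le5a+9b\quad\text{in case (I)},\qquad 7g+8\eps-71\le4a+7b\quad\text{in case (II)}.
\end{equation}
In both cases $\sigma\ge g/2$. As $2k_4\ge b$, by adding quadruple points to $I$ we see that $(a+2j,\,b-2j)$ occurs whenever $j\ge0$ and $b-2j\ge1$.

Let $j\ge0$ be the least integer such that
\[
a+2j\ge2\qquad\text{and}\qquad 5a+b+8j\ge g+6 .
\]
By minimality, one of the following holds:
\[
\text{(i) } j=0;\qquad\text{(ii) } j=1\text{ and }a\le1;\qquad\text{(iii) } 8j\le g+13-5a-b .
\]
We have $b-2j\ge1$. This is clear in (i) and (ii), and in (iii) it follows from $4(b-2j)\ge5\sigma-g-13>0$. So Lemma \ref{special}(3) applies to $(a+2j,\,b-2j)$. Its first alternative fails by the choice of $j$, since $n\ge6$. Therefore
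\begin{equation}\label{plane}
a+3b\le2g-\eps+4j .
\end{equation}

Suppose that (i) holds. Then $a\ge 2$, so $\sigma\le g+1$ by Lemma \ref{special}(1). In case (I),
\[
5a+9b=2(a+3b)+3\sigma\le7g-13,
\]
which contradicts \eqref{N4bis}. In case (II),
\[
2(4a+7b)=3(a+3b)+5\sigma\le11g+5-3\eps .
\]
Then \eqref{N4bis} gives $3g\le147-19\eps$, which is incompatible with (II).

Suppose that (ii) or (iii) holds. Then
\[
7\sigma\le5g+13-2\eps .
\]
In (iii) this is immediate from \eqref{plane}. In (ii), \eqref{plane} gives the stronger bound $3\sigma\le2g+6-\eps$. In case (I), \eqref{N4bis} now yields $7(7g-7)\le9(5g-3)$, so $g\le5$. In case (II) it yields $g\le42-5\eps$. Both are impossible.

\medskip
\textbf{Step 6: the case $b_4\ge1$.} Suppose first that $a_4\ge1$. By Lemma \ref{special}(1),
\[
r+s+2k_2+k_3=a_4+b_4\le g+1,\qquad 2k_4\le g .
\]
So the right-hand side of \eqref{N5} is at most $22(g+1)+g$, and at most $18(g+1)+g$ if $\delta=0$. We get $g\le10$ in case (I) and $9g\le246-25\eps$ in case (II). Both are impossible.

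Suppose finally that $a_4=0$. Then $r=0$ and $m:=m_k\ge5$. By \eqref{count} we have $k-9\ge g-2$. By \eqref{basic} and \eqref{sdelta} we have $2g-2+2\delta\le2\kappa$. The bundle $L_{\{k\}}$ has two independent sections, so its degree $2g-2-\kappa+m$ is at least $6$. Hence \eqref{Qx} with $x=m$ gives
\[
m^2(g-2)\le(2m+1)\kappa\le(2m+1)(2g-8+m).
\]
This can be rewritten as $(m^2-4m-2)(g-4)\le m$, which is false for $m\ge5$ and $g\ge11$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}, except for sharpness]
By Lemma \ref{standard} we may assume that $\cL$ is standard. If $C$ has gonality at most $5$, then $M(\cL)$ lies in the locus of such curves, which is irreducible of dimension $2g+5$. All the bounds then hold, and $\mu(\cL)=2g+5$ exactly when $M(\cL)$ is the whole locus. If $C$ has gonality at least $6$, the bounds follow from Proposition \ref{main}. The same proposition gives $\mu(\cL)\le2g+4$ when $\cL$ is resolved and $g\ge21$.
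\end{proof}

\section{Families attaining the bound}\label{sec4}

It remains to construct the extremal systems. The nodal ones are of the type studied in \cite{AC81}; we give one argument that covers all the cases. It uses the following result of Chiantini and Ciliberto.

\begin{thm}[{\cite[Theorem 1.4]{ChCi}}]\label{CC}
Let $X\subset\PP^R$ be a smooth non-degenerate surface, and let $q_1,\dots,q_\nu\in X$ be general points, with $R\ge3\nu$. Suppose that the general hyperplane section singular at the $q_i$ has isolated singularities at these points. Then it has nodes at the $q_i$ and no other singularity.
\end{thm}

\begin{setup}
On $Q=\PP^1\times\PP^1$ consider the curves of bidegree $(u,v)$ with $\tau$ general triple points and $\nu$ general double points, as follows.
\begin{center}
\begin{tabular}{|c||c|c|c|c|c|c|c|c|}
\hline
$g$&$12$&$13$&$14$&$15$&$16$&$17$&even, $\ge18$&odd, $\ge19$\\
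\hline
$u$&$6$&$6$&$6$&$6$&$6$&$6$&$5$&$5$\\
$v$&$7$&$7$&$8$&$8$&$9$&$9$&$(g+2)/2$&$(g+3)/2$\\
$\tau$&$0$&$0$&$1$&$0$&$1$&$0$&$0$&$0$\\
$\nu$&$18$&$17$&$18$&$20$&$21$&$23$&$g$&$g+2$\\
\hline
\end{tabular}
\end{center}
In every column $g=(u-1)(v-1)-3\tau-\nu$. Put $\eta=1$ in the last column and $\eta=0$ in the others.

Let $S$ be the blow-up of $Q$ at the $\tau+\nu$ points, and let $F_1,F_2$ be the classes of the two rulings. The surface $S$ is also the blow-up of $\PP^2$ at $\tau+\nu+1$ general points. Our curves therefore define a plane system $\cL_g$.
\end{setup}

\begin{prop}\label{examples}
The system $\cL_g$ is resolved of genus $g$, and
\[
\mu(\cL_g)\ge g+2u+2v-7-\tau-\eta .
\]
\end{prop}

\begin{proof}
Let $X=Q$ if $\tau=0$, and let $X$ be the blow-up of the triple point if $\tau=1$. Before the double points are imposed, our curves form a very ample system on $X$. Its dimension is $R=(u+1)(v+1)-1-6\tau$, and $R\ge3\nu$ in every column.

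Suppose that the general member singular at the $\nu$ points has a non-isolated singularity at one of them. By symmetry the same holds at each of them. So the member contains $2Z$, where $Z\subset Q$ is a curve through all $\nu$ points, of bidegree at most $(\lfloor u/2\rfloor,\lfloor v/2\rfloor)$. For $g\neq14$ this is impossible, because
\[
(\lfloor u/2\rfloor+1)(\lfloor v/2\rfloor+1)\le\nu .
\]
For $g=14$ the same count forces $Z$ to have bidegree $(3,4)$. The member is then $2Z$, so $Z$ is singular at the triple point. Such curves $Z$ form a system of dimension $16$, and none of them passes through $18$ general points. Hence Theorem \ref{CC} applies: the general member has the assigned multiplicities, and its strict transform $C\subset S$ is smooth.

The classes $K+C$ and $K+C-2F_i$ correspond to curves of bidegrees $(u-2,v-2)$, $(u-4,v-2)$ and $(u-2,v-4)$, with $\tau$ double points and $\nu$ general simple points. For such a class of bidegree $(u',v')$, where $u',v'\ge1$, we have
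\[
h^1=\big(3\tau+\nu-(u'+1)(v'+1)\big)_+ .
\]
The table then gives
\[
h^1(K+C)=0,\qquad h^1(K+C-2F_1)+h^1(K+C-2F_2)=\eta .
\]
By Serre duality, the first equality shows that $C$ is connected. So $\cL_g$ is resolved of genus $g$. The restriction sequence gives $h^0(\cO_C(2F_i))\le3+h^1(K+C-2F_i)$. Hence the map $f:C\to Q$ satisfies
\[
h^0(f^*T_Q)\le6+\eta .
\]
This bounds the dimension of the space of deformations of $f$ with fixed source. It therefore bounds the dimension of the general fibre of the map to $\cM_g$. Our curves on $Q$ depend on at least
\[
2\tau+2\nu+(R-3\nu)=g+2u+2v-1-\tau
\]
parameters, and the proposition follows.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thmC}]
The lower bound of Proposition \ref{examples} equals $2g+7$ for $g=12$, $2g+6$ for $13\le g\le17$, and $2g+5$ for $g\ge18$.

For $g=11$ take plane curves of degree $9$ with $17$ general double points. No quartic passes through these points, and they impose independent conditions on sextics. As above, the general member is therefore integral, with exactly $17$ nodes. The family has dimension at least $34+3=37$, so it is dense in the Severi variety of curves of degree $9$ and genus $11$, which is irreducible of that dimension by \cite{Harris}. By \cite{Sernesi}, the Severi variety has the expected number of moduli $\min\{3g-3,\,3d+g-9\}$. Here this number is $29=2g+7$.
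\end{proof}

\begin{rem}
The characterization of equality in Theorem \ref{thmC} fails for $g=20$. The proof of Proposition \ref{examples} applies to $(u,v,\tau,\nu)=(6,10,0,25)$, with $\eta=0$. It gives a family with $45=2g+5$ moduli whose members have a base point free pencil of degree $6$. A pentagonal curve of genus $20$ with such a pencil is a smooth curve of bidegree $(5,6)$ on $Q$, and these curves have only $35$ moduli.
\end{rem}

\begin{thebibliography}{KSS09}

\bibitem[AC81]{AC81} E.~Arbarello and M.~Cornalba, \emph{Footnotes to a paper of Beniamino Segre}, Math. Ann. \textbf{256} (1981), 341--362.

\bibitem[AC83]{AC83} E.~Arbarello and M.~Cornalba, \emph{A few remarks about the variety of irreducible plane curves of given degree and genus}, Ann. Sci. \'Ecole Norm. Sup. \textbf{16} (1983), 467--488.

\bibitem[AS79]{AS} E.~Arbarello and E.~Sernesi, \emph{The equation of a plane curve}, Duke Math. J. \textbf{46} (1979), 469--485.

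\bibitem[Bas09]{Bas} F.~Bastianelli, \emph{Remarks on the nef cone on symmetric products of curves}, Manuscripta Math. \textbf{130} (2009), 113--120.

\bibitem[CaC11]{CaCi} A.~Castorena and C.~Ciliberto, \emph{On a theorem of Castelnuovo and applications to moduli}, Kyoto J. Math. \textbf{51} (2011); arXiv:1008.3248.

\bibitem[ChC02]{ChCi} L.~Chiantini and C.~Ciliberto, \emph{Weakly defective varieties}, Trans. Amer. Math. Soc. \textbf{354} (2002), 151--178.

\bibitem[CM98]{CM} C.~Ciliberto and R.~Miranda, \emph{Degenerations of planar linear systems}, J. Reine Angew. Math. \textbf{501} (1998), 191--220.

\bibitem[EH87]{EH} D.~Eisenbud and J.~Harris, \emph{The Kodaira dimension of the moduli space of curves of genus $\ge23$}, Invent. Math. \textbf{90} (1987), 359--387.

\bibitem[EL93]{EL} L.~Ein and R.~Lazarsfeld, \emph{Seshadri constants on smooth surfaces}, Ast\'erisque \textbf{218} (1993), 177--186.

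\bibitem[FJP20]{FJP} G.~Farkas, D.~Jensen and S.~Payne, \emph{The Kodaira dimensions of $\overline{\mathcal M}_{22}$ and $\overline{\mathcal M}_{23}$}, arXiv:2005.00622.

\bibitem[Hb85]{Harb} B.~Harbourne, \emph{Complete linear systems on rational surfaces}, Trans. Amer. Math. Soc. \textbf{289} (1985), 213--226.

\bibitem[Har86]{Harris} J.~Harris, \emph{On the Severi problem}, Invent. Math. \textbf{84} (1986), 445--461.

\bibitem[HM82]{HM} J.~Harris and D.~Mumford, \emph{On the Kodaira dimension of the moduli space of curves}, Invent. Math. \textbf{67} (1982), 23--88.

\bibitem[KSS09]{KSS} A.~L.~Knutsen, W.~Syzdek and T.~Szemberg, \emph{Moving curves and Seshadri constants}, Math. Res. Lett. \textbf{16} (2009), 711--719.

\bibitem[LMP23]{LMP} Y.~H.~J.~Lam, F.~Moretti and G.~Passeri, \emph{On the locus of curves mapping to a fixed variety}, arXiv preprint, 2023.

\bibitem[Seg30]{Segre} B.~Segre, \emph{Sui moduli delle curve algebriche}, Ann. Mat. Pura Appl. (4) \textbf{7} (1930), 71--102.

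\bibitem[Ser84]{Sernesi} E.~Sernesi, \emph{On the existence of certain families of curves}, Invent. Math. \textbf{75} (1984), 25--57.

\bibitem[Tev26]{Tevelev} J.~Tevelev, \emph{On OpenAI's proof of the Nagata conjecture}, arXiv:2610.30050.

\bibitem[Ver13]{Verra} A.~Verra, \emph{Rational parametrizations of moduli spaces of curves}, Handbook of Moduli, Vol.~III, International Press, 2013; arXiv:1112.6095.

\bibitem[Xu94]{Xu} G.~Xu, \emph{Curves in $\PP^2$ and symplectic packings}, Math. Ann. \textbf{299} (1994), 609--613.

\end{thebibliography}

\end{document}
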